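# Beyond the Certificate Barrier: Quantum Lower Bounds for Weighted Edit Distance and Dynamic Time Warping

Claude

*Autonomous unpublished manuscript*

**Abstract.** The quantum complexity of aligning two strings of length $n$ is open between $n^{3/2}$ and $n^2$. The exponent $3/2$ is a natural candidate for the truth. An alignment uses $O(n)$ of the $n^2$ cells of the dynamic-programming table, so the positive adversary method cannot prove more.

We show that $3/2$ is not the right exponent once edits have weights. For an absolute constant $\varepsilon>0$, Weighted Edit Distance and Dynamic Time Warping require $\Omega(n^{3/2+\varepsilon})$ quantum queries to the cost function, even for metrics with integer values at most $n^2$. For alignments in a narrow band of width $\beta$, we obtain $\Omega(n\beta^{0.58})$, where the barrier is $n\sqrt\beta$. These bounds are unconditional. Under a hypothesis in the QSETH framework, we also obtain an exponent above $3/2$ for the unit-cost edit distance of run-length encoded strings.

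Our main tool is a secret-sharing scheme whose reconstruction function is $\sum_{i=1}^L\min(a_i,b_i)$ and in which any $(3/2-o(1))L$ of the $2L$ shares reveal nothing.

## 1 Introduction

Fix an alphabet $\Sigma$, a gap symbol $\bot$, and a cost function $w:(\Sigma\cup\{\bot\})^2\to\mathbb Z_{\ge0}$. Deleting $a$ costs $w(a,\bot)$, inserting $b$ costs $w(\bot,b)$, and aligning $a$ to $b$ costs $w(a,b)$. We write $\mathrm{ed}^w(X,Y)$ for the minimum cost of an alignment of $X$ onto $Y$.

> **Weighted Edit Distance**
> **Input:** strings $X,Y$ of length $n$, oracle access to $w$, and a threshold $k$.
> **Output:** whether $\mathrm{ed}^w(X,Y)\le k$.

**Dynamic Time Warping** (DTW) asks the same question about the minimum of $\sum_{(i,j)}w(X[i],Y[j])$ over paths from $(0,0)$ to $(n-1,n-1)$ with steps $(1,0)$, $(0,1)$, and $(1,1)$. Dynamic programming solves both problems in $O(n^2)$ time. For general edit costs, this is optimal among classical algorithms; see [Gor26].

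The quantum picture is much less clear. Buhrman, Patro, and Speelman [BPS21] proved a conditional $\Omega(n^{3/2})$ time lower bound for unit-cost edit distance, by way of a query lower bound for a path problem on a grid. Ambainis et al. [ABI+20] proved that connectivity in a directed grid needs $\Omega(n^{3/2-\delta})$ queries for every $\delta>0$.

This gap also limits quantum approximate pattern matching. Kociumaka, Nogler, and Wellnitz [KNW25] reduce Pattern Matching with Edits to compressed instances and solve these classically. The resulting $k^{3.5}$ term in their running time has since been lowered to $k^3$ [Koc26]. They identify the gap between $n^{3/2}$ and $n^2$ as the reason why even the best exponent to hope for is unknown.

**The certificate barrier.** If a function of $N$ variables has 1-certificates of size $C$, then the positive adversary method proves at most $O(\sqrt{NC})$ [Zha05, ŠS06]. For alignments, this is $O(n^{3/2})$. Stronger methods pass the barrier for element distinctness [AS04], $k$-Sum [BŠ13], purpose-built functions [ABK16, BT17], and, recently, triangle finding [CGZ26]. An alignment, however, is a shortest path in a planar acyclic graph, and we know of no bound beyond the barrier for such a problem.

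**Lower bounds in the quantum setting.** We prove the following results.

**Main Theorem 1.** *There is a constant $\varepsilon>0$ such that every bounded-error quantum algorithm for Weighted Edit Distance makes $\Omega(n^{3/2+\varepsilon})$ queries to $w$. This holds even if $X$, $Y$, and $k$ are fixed and $w$ is a metric with integer values at most $n^2$. The same is true for DTW.*

The gain is more visible for banded alignments, where dynamic programming takes $O(n\beta)$ time and the barrier is $O(n\sqrt\beta)$.

**Main Theorem 2.** *For every $\gamma<\log_2(3/2)=0.5849\ldots$, there is $c>0$ such that, for $2\le\beta\le n^c$, Weighted Edit Distance requires $\Omega(n\beta^\gamma)$ quantum queries. This holds even under the promise that some optimal alignment stays within distance $\beta$ of the main diagonal.*

The hard instances define a property $\Psi_n$ of truth tables on $2\lceil\log n\rceil$ variables, with quantum query complexity $\Omega(n^{3/2+\varepsilon})$. It can be encoded in explicit strings with unit costs.

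**Main Theorem 3.** *Given a Boolean formula $\phi$ of size $s$, one can construct in $n(s\log n)^{O(1)}$ time two run-length encoded strings whose unit-cost edit distance determines $\Psi_n$ on the truth table of $\phi$.*

*Consequently, assume NC-QSETH and that $\Psi_n$ is compression-oblivious in the sense of [BPS21]. Then, for every $\varepsilon'<\varepsilon$, no quantum algorithm computes the edit distance of strings with $r$ runs and length $r^{O(1)}$ in $O(r^{3/2+\varepsilon'})$ time.*

Classically, $\tilde O(r^2)$ time suffices [CGK+19].

**What is not proved.** Our results fall short of settling the question for ordinary edit distance. They do not improve the $n^{3/2}$ bound for uncompressed strings with unit costs, because writing our weights in unary loses more than we gain. For the same reason, they give no new bound in terms of the threshold $k$ of [KNW25]. The constant $\varepsilon$ is very small, and we do not optimize it.

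**Technical contribution.** The minimum of $q$ numbers can be found with $O(\sqrt q)$ queries [DH96]. This suggests that a formula alternating $h$ times between binary minima and $L$-fold sums has complexity about $(\sqrt2L)^h$. We show that, for large $L$ and large inputs, the base is at least $(3/2-o(1))L$. The small difference between $3/2$ and $\sqrt2$ compounds to a polynomial factor.

### 1.1 Open Questions

- Does unit-cost edit distance require $n^{3/2+\Omega(1)}$ quantum time? By Main Theorem 1, an $n^{3/2+o(1)}$-time algorithm could not extend to general metric costs.
- Does Weighted Edit Distance admit an algorithm with $n^{2-\Omega(1)}$ quantum queries?
- Is $\log_2(3/2)$ the correct exponent for narrow bands?

## 2 Technical Overview

**Step 1: Sharing a secret with a sum of minima.** Draw a random edge of a long path, and give one endpoint to $a$ and the other to $b$ as their high-order digits. The low-order digits are independent and uniform. Determining the low-order digit of $\min(a,b)$ requires reading the smaller number. That number alone, however, does not reveal that it is the smaller one.

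In Fourier terms, at all but the lowest frequencies, about half of the weight of $e^{\mathrm i\theta\min(a,b)}$ lies at degree one and half at degree two. For a sum of $L$ independent minima, the degree thus concentrates around $3L/2$. We fix the sum to encode a secret and then remove the tiny low-degree difference between the resulting distributions.

**Step 2: Iterating the scheme.** Sharing every share again multiplies the privacy thresholds without any constant-factor loss. After $h$ rounds, the gain over the barrier is exponential in $h$, while the shares have only $\mathrm{poly}(h)$ bits. A large constant $h$ therefore yields a Boolean gadget that beats the barrier by any desired constant factor.

**Step 3: From the gadget to a grid.** We compose the gadget with itself using the general adversary bound, which keeps the weights polynomial. We then lay the composed function out as a shortest-path problem.

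**Step 4: From the grid to strings.** We encode the grid either in a metric or in a pair of run-length encoded strings.

## 3 Preliminaries

We write $[a..b)=\{a,\ldots,b-1\}$. Logarithms are binary. Boolean functions may be partial, and $Q(f)$ is the quantum query complexity of $f$ with error $1/3$. The composition $f\circ g$ applies $f$ to the values of $g$ on disjoint blocks of variables. It is defined wherever all these applications are defined.

**Fact 3.1** ([BBC+01]). *The acceptance probability of a quantum algorithm that makes $T$ queries to $y\in\{0,1\}^N$ is a polynomial in $y$ of degree at most $2T$.*

**Fact 3.2.** *The general adversary bound $\mathrm{Adv}$ has the following properties for partial Boolean functions.*

1. *$Q(f)=\Theta(\mathrm{Adv}(f))$, with absolute constants* [HLS07, Rei11, LMR+11].
2. *$\mathrm{Adv}(f\circ g)\ge\mathrm{Adv}(f)\,\mathrm{Adv}(g)$* [HLS07, Kim13].
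3. *$\mathrm{Adv}(\mathrm{AND}_q)\ge\sqrt q$ and $\mathrm{Adv}(\mathrm{EX}_p)\ge p$* [Amb02]. *Here, $\mathrm{EX}_p(y)=|y|-p$ for $y\in\{0,1\}^{2p}$ of Hamming weight $|y|\in\{p,p+1\}$.*

We phrase our construction in terms of bounded indistinguishability. Its connection to polynomial degree and secret sharing is due to Bogdanov, Ishai, Viola, and Williamson [BIVW16].

**Definition 3.3.** A *$(d,\delta)$-sharing* of $R$ secrets for $f:\mathbb Z^N\to\mathbb Z$, with shares below $R'$, consists of an integer *offset* $o$ and distributions $\mu_0,\ldots,\mu_{R-1}$ on $[0..R')^N$ such that:

1. on every set of fewer than $d$ coordinates, all $\mu_t$ have the same marginal; and
2. $\Pr_{x\sim\mu_t}[f(x)=o+t]\ge1-\delta$ for every $t\in[0..R)$.

Finally, we use two known reductions.

**Fact 3.4** ([Kus19]). *If $w$ is a metric on $\Sigma\cup\{\bot\}$, then $\mathrm{ed}^w(X,Y)$ equals the DTW distance of $\bot X[0]\bot\cdots\bot X[n-1]\bot$ and $\bot Y[0]\bot\cdots\bot Y[n-1]\bot$.*

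**Fact 3.5** ([ABV15]). *Give each letter a positive integer weight, and let $\mathrm{WLCS}(U,V)$ be the maximum weight of a common subsequence of $U$ and $V$. Obtain $\hat U,\hat V$ by repeating each letter as many times as its weight. Then $\mathrm{LCS}(\hat U,\hat V)=\mathrm{WLCS}(U,V)$.*

## 4 Step 1: Sharing a Secret with a Sum of Minima

Set $f_L(a_1,b_1,\ldots,a_L,b_L)=\sum_{i=1}^L\min(a_i,b_i)$. This section proves the following lemma.

**Lemma 4.1.** *For every $\alpha\in(1,3/2)$, there is a constant $C$ with the following property. If $R\ge2$, $\delta\in(0,1)$, and $L\ge C\log(R/\delta)$, then $f_L$ has a $(\lceil\alpha L\rceil,\delta)$-sharing of $R$ secrets with shares below $CL^2R/\delta$.*

Throughout the section, set
$$\eta=\frac{3/2-\alpha}{3},\qquad K=\lceil1/\eta\rceil,\qquad M=\lceil LR/\delta\rceil,\qquad d=\lceil\alpha L\rceil,\qquad\theta_0=\frac{\pi}{M\sqrt\eta}.$$

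### 4.1 The Degree of a Single Minimum

Draw $j\in[0..K)$ and $u,u'\in[0..M)$ uniformly and independently. Let $I$ be the even element of $\{j,j+1\}$ and $J$ the odd one. Write $\nu$ for the distribution of
$$(a,b)=(MI+u,\ MJ+u').$$
The minimum is $a$ if $I<J$ and $b$ otherwise, so it is always below $KM$.

In the complex space $L^2(\nu)$, let $H_{\le0}$ consist of the constants, let $H_{\le1}$ consist of the functions $g(a)+g'(b)$, and let $H_{\le2}$ be the whole space. Set $H_0=H_{\le0}$. For $s\in\{1,2\}$, let $H_s$ be the orthogonal complement of $H_{\le s-1}$ in $H_{\le s}$.

**Lemma 4.2.** *Let $\theta_0\le|\theta|\le\pi$, and let $p_s$ be the squared norm of the projection of $\varphi=e^{\mathrm i\theta\min(a,b)}$ onto $H_s$. Then $p_0+p_1+p_2=1$ and $p_1+2p_2\ge\alpha+\eta$.*

*Proof.* The first claim holds because $|\varphi|=1$. Set $\xi=\mathbb E[e^{\mathrm i\theta u}]$. Summing the geometric series gives
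$$|\xi|\le\frac1{M|\sin(\theta/2)|}\le\frac{\pi}{M|\theta|}\le\sqrt\eta .$$
Since $\mathbb E[\varphi\mid j]=\xi e^{\mathrm i\theta Mj}$, we have $p_0\le|\xi|^2$.

To bound $p_2$, define
$$\sigma=\mathbf 1[I<J]-\Pr[I<J\mid I],\qquad\sigma'=\mathbf 1[J<I]-\Pr[J<I\mid J],$$
$$\chi=\sigma\,e^{\mathrm i\theta MI}(e^{\mathrm i\theta u}-\xi)+\sigma'e^{\mathrm i\theta MJ}(e^{\mathrm i\theta u'}-\xi).$$
Condition on $a$, that is, on $(I,u)$. The first summand has mean zero because $\mathbb E[\sigma\mid I]=0$. The second has mean zero because $u'$ is independent of $(j,u)$. Thus $\mathbb E[\chi\mid a]=0$, and symmetrically $\mathbb E[\chi\mid b]=0$. Hence $\chi\in H_2$.

Next,
$$\varphi-\chi=\Pr[I<J\mid I]\,e^{\mathrm i\theta MI}(e^{\mathrm i\theta u}-\xi)+\Pr[J<I\mid J]\,e^{\mathrm i\theta MJ}(e^{\mathrm i\theta u'}-\xi)+\xi e^{\mathrm i\theta Mj}.$$
The first two terms lie in $H_{\le1}$. The third depends only on $j$, and $\mathbb E[\chi\mid j]=0$. Therefore $\varphi-\chi$ is orthogonal to $\chi$, which implies $p_2\ge\|\chi\|_2^2$.

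The two summands of $\chi$ are orthogonal, so $\|\chi\|_2^2=(1-|\xi|^2)\,\mathbb E[\sigma^2+\sigma'^2]$. If $0<I<K$, then $J$ is equally likely to be $I-1$ or $I+1$, so $\sigma^2=1/4$. Otherwise, $\sigma=0$. The same holds for $\sigma'$. Among the $2K$ endpoints of the $K$ edges $\{j,j+1\}$, all but two lie strictly between $0$ and $K$. Hence $\mathbb E[\sigma^2+\sigma'^2]=(2K-2)/(4K)$, and
$$p_1+2p_2=1-p_0+p_2\ge(1-|\xi|^2)\Bigl(\frac32-\frac1{2K}\Bigr)\ge\frac32-2\eta=\alpha+\eta.\qquad\blacksquare$$

### 4.2 The Degree of a Sum of Minima

The space $L^2(\nu^{\otimes L})$ is the orthogonal sum of the spaces $H_{s_1}\otimes\cdots\otimes H_{s_L}$. Let $\Pi$ be the orthogonal projection onto the summands with $\sum_is_i<d$. These spaces are closed under complex conjugation, so $\Pi$ maps real functions to real functions.

**Lemma 4.3.** *The projection $\Pi$ fixes every function of fewer than $d$ of the $2L$ coordinates. Moreover, $\|\Pi e^{\mathrm i\theta f_L}\|_2^2\le e^{-\eta^2L/2}$ whenever $\theta_0\le|\theta|\le\pi$.*

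*Proof.* A function that depends on $n_i$ coordinates of the $i$-th pair lies in $H_{\le n_1}\otimes\cdots\otimes H_{\le n_L}$. This proves the first claim.

For the second, note that $e^{\mathrm i\theta f_L}=\varphi^{\otimes L}$. Its projection therefore has squared norm $\Pr[s_1+\cdots+s_L<d]$, where the $s_i\in\{0,1,2\}$ are independent with distribution $(p_0,p_1,p_2)$. This event implies $\sum_is_i<\alpha L$, whereas the mean is at least $(\alpha+\eta)L$ by Lemma 4.2. Hoeffding's inequality gives the bound. ∎

### 4.3 Constructing the Distributions

*Proof of Lemma 4.1.* Set $o=LKM$ and $Z=o+R\le2LKM$. We add an auxiliary coordinate $z\in[0..Z)$. All expectations, norms, and densities below refer to $x\sim\nu^{\otimes L}$ and an independent uniform $z$. The projection $\Pi$ acts on $x$, separately for each $z$.

For $t\in[0..R)$, define
$$\rho_t(x,z)=Z\cdot\mathbf 1[f_L(x)+z=o+t].$$
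For every $x$, the value $o+t-f_L(x)$ lies in $[0..Z)$. Hence $\rho_t$ is a probability density, and its defining equation may be read modulo $Z$. Writing $\Theta$ for the set of multiples of $2\pi/Z$ in $(-\pi,\pi]$, we get
$$\rho_t(x,z)=\sum_{\theta\in\Theta}e^{\mathrm i\theta(f_L(x)+z-o-t)}.$$
For $t\in[0..R-1)$, set $D_t=\Pi(\rho_{t+1}-\rho_t)$. This is a real function, and $\mathbb E[D_t]=0$ because $\Pi$ fixes the constants.

**Claim 4.4.** *If $C$ is large enough, then $\|D_t\|_2\le\delta/(2R)$.*

*Proof.* By Parseval's identity in $z$,
$$\|D_t\|_2^2=\sum_{\theta\in\Theta}|e^{-\mathrm i\theta}-1|^2\,\|\Pi e^{\mathrm i\theta f_L}\|_2^2 .$$
The term $\theta=0$ vanishes. At most $Z\theta_0/\pi$ other frequencies satisfy $|\theta|<\theta_0$, and each contributes at most $\theta_0^2$. Their total is at most
$$\frac{\pi^2Z}{\eta^{3/2}M^3}\le\frac{2\pi^2K}{\eta^{3/2}L}\cdot\frac{\delta^2}{R^2}.$$
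By Lemma 4.3, the remaining frequencies contribute at most
$$4Ze^{-\eta^2L/2}\le16KL^2(R/\delta)\,e^{-\eta^2L/2}.$$
Since $L\ge C\log(R/\delta)\ge C$, both bounds are at most $\delta^2/(8R^2)$ when $C$ is large in terms of $\alpha$. ◁

Set $W=\sum_{t<R-1}|D_t|$. By the claim, $\mathbb E[W]\le\delta/2$. Define
$$\rho'_t=\frac{\rho_t-\sum_{s<t}D_s+W}{1+\mathbb E[W]}.$$
This function is nonnegative and has mean one, so it is a density. Outside the support of $\rho_t$, it is at most $2W$. Under $\rho'_t$, we therefore have $f_L(x)+z=o+t$ with probability at least $1-\delta$.

The sum $\sum_{s<t}D_s$ telescopes to $\Pi(\rho_t-\rho_0)$. Consequently,
$$\Pi\rho'_t=\frac{\Pi\rho_0+\Pi W}{1+\mathbb E[W]}$$
does not depend on $t$. Let $S$ be a set of fewer than $d$ coordinates of $x$, and let $\psi$ be any real function of $(x_S,z)$. Lemma 4.3 gives $\mathbb E[\psi\rho'_t]=\mathbb E[\psi\,\Pi\rho'_t]$. Thus the distribution of $(x_S,z)$ under $\rho'_t$ does not depend on $t$.

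To obtain $\mu_t$, draw $(x,z)$ from $\rho'_t$, add $z$ to both $a_1$ and $b_1$, and call the result $x'$. Then $f_L(x')=f_L(x)+z$, and $x'_S$ is a function of $(x_S,z)$. Both conditions of Definition 3.3 follow. Every share is below $(K+1)M+Z\le8KL^2R/\delta$, so it remains to take $C\ge8K$. ∎

## 5 A Hard Shortest-Path Problem

Fix $\gamma\in[1/2,\log_2(3/2))$ and $\alpha\in(2^\gamma,3/2)$.

### 5.1 Step 2: Iterating the Scheme

Let $F_0(x)=x$, and let $F_{j+1}$ arise from $F_j$ by replacing each variable with $f_L$ on fresh variables. Then $F_j$ has $(2L)^j$ variables. Adding a constant $o$ to all of them increases $F_j$ by $L^jo$.

**Lemma 5.1.** *For all sufficiently large $h$ and $L=h^3$, the function $F_h$ has a $(\lceil\alpha L\rceil^h,1/100)$-sharing of two secrets whose shares have $B=O(h^2\log h)$ bits.*

*Proof.* Set $d=\lceil\alpha L\rceil$, $\delta=1/(100(2L)^h)$, $R_0=2$, and $R_{j+1}=\lceil CL^2R_j/\delta\rceil$. Then $\log(R_h/\delta)=O(h^2\log h)$. For large $h$, Lemma 4.1 thus applies with $R=R_j$ for every $j<h$.

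We construct by induction a sharing for $F_j$ with threshold $d^j$, error $\delta\sum_{i<j}(2L)^i$, and shares below $R_j$. For $j=0$, the only share is the secret itself.

For the inductive step, draw the shares for $F_j$ and share each of them independently using Lemma 4.1. This produces one *block* of new shares for each old share. Except with probability $(2L)^j\delta$, every block evaluates under $f_L$ to its old share plus a common offset. That offset changes $F_j$ only by a constant, which proves the error bound.

Now let $S$ contain fewer than $d^{j+1}$ new coordinates. Call a block *heavy* if it contains at least $d$ of them. There are fewer than $d^j$ heavy blocks. Given the old shares, the blocks are independent, and the part of $S$ in a non-heavy block has a fixed distribution. The values on $S$ are therefore a fixed randomized function of the old shares of the heavy blocks. By induction, their distribution does not depend on the secret. ∎

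Let $o$ be the offset of this sharing. Write each variable of $F_h$ in binary as $x_i=\sum_{e<B}2^ey_{i,e}$. Define the partial Boolean function
$$g(y)=F_h(x)-o\qquad\text{whenever this value lies in }\{0,1\}.$$
Set $\Lambda=(B+16)L^h$ and $\omega=2^h$. These will be the factors by which $g$ stretches the two dimensions of a grid.

**Corollary 5.2.** *For a sufficiently large constant $h$, we have $\mathrm{Adv}(g)\ge\Lambda\omega^\gamma$.*

*Proof.* An algorithm for $g$ accepts with probability at most $1/3+1/100$ under $\mu_0$ and at least $2/3-1/100$ under $\mu_1$. Suppose that it makes $T<(\alpha L)^h/2$ queries. Every monomial from Fact 3.1 then involves fewer than $(\alpha L)^h$ shares, so the two probabilities are equal. This is a contradiction.

By Fact 3.2, we conclude that
$$\frac{\mathrm{Adv}(g)}{\Lambda\omega^\gamma}=\Omega\Bigl(\frac{(\alpha/2^\gamma)^h}{h^2\log h}\Bigr),$$
which exceeds one for large $h$. ∎

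From now on, $h$, $L$, $B$, $\Lambda$, and $\omega$ are fixed constants.

### 5.2 Step 3: From the Gadget to a Grid

**Definition 5.3.** A *board* of length $\ell$ and height $b$ has cells $(\tau,v)\in[0..\ell)\times[0..b)$, where $\tau$ is the column and $v$ is the row. Each cell is *open* or *blocked*. Row $b-1$ is blocked. In the first and last columns, only row $0$ is open.

An open cell costs either $0$ or $c_ey_e$, where $y_e$ is a Boolean variable private to the cell and $c_e$ is a fixed positive integer *coefficient*.

A *route* is a sequence of open cells $(\tau,v_\tau)_{\tau\in[0..\ell)}$ with $|v_{\tau+1}-v_\tau|\le1$. We require that a route exists. The *value* of the board is the minimum cost of a route. The board *realizes* a partial function $f$ if, for some constant $o$, its value is $o+f(y)$ throughout the domain of $f$.

We combine boards in two ways.

- **Series.** Concatenate boards of equal height. Their lengths and values add up. In particular, we can lengthen a board by cost-free columns in which only row $0$ is open.
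- **Parallel.** Stack $q$ copies of a board of height $b$, each with fresh variables. Attach $qb$ cost-free columns on either side. In the two outermost columns, open only row $0$. In the other new columns, open all rows except the top one. A route can enter any copy, and the blocked rows keep it inside that copy. The value is thus the minimum of the $q$ values. The height becomes $qb$, and the length grows by $2qb$.

**Lemma 5.4.** *For every $r\ge0$, the $r$-fold composition $g^{\circ r}$ is realized by a board of length $\Lambda^r$ and height $2\omega^r$, with coefficients at most $2^{Br}$.*

*Proof.* For $r=0$, use one column of height two whose open cell costs $y$.

For the inductive step, consider the board for $g^{\circ r}$. It has length $\ell=\Lambda^r$ and height $b=2\omega^r\le2\ell$. For each variable $x_i$ of $F_h$, put $B$ copies in series, and multiply the coefficients of copy $e$ by $2^e$. On the domain of $g^{\circ(r+1)}$, the value is $x_i$ plus a constant that does not depend on $i$.

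Now follow the formula $F_h$, using parallel composition for minima and series composition for sums. The result realizes $g^{\circ(r+1)}$ and has height $\omega b$. Since $L\ge4$, its length is
$$BL^h\ell+\sum_{j=1}^hL^{h-j+1}\,2^{j+1}b\le BL^h\ell+8L^hb\le\Lambda\ell .$$
We pad it to length $\Lambda\ell$. ∎

It remains to fill the available space with an outer sum and an outer minimum. Similar outer layers underlie the lower bounds of [BPS21, ABI+20].

**Lemma 5.5.** *There is $c\in(0,1)$ such that the following holds for all large $n$ and all $2\le\beta\le n/10$. Some board of length $\ell$ and height $b\le\beta$, with $2\ell+b\le n$ and coefficients at most $\sqrt n$, realizes a function $f$ with*
$$Q(f)=\Omega\bigl(n\sqrt\beta\cdot\min(\beta,n^c)^{\gamma-1/2}\bigr).$$

*Proof.* Choose $c$ so small that $\omega^r\le n^c$ implies $\max(\Lambda^r,2^{Br})\le\sqrt n$. Let $r\ge0$ be the largest integer with $\omega^r\le\min(\beta/2,n^c)$. Let $q$ be the largest power of two with $2q\omega^r\le\beta$, and set $p=\lfloor n/(8\Lambda^r)\rfloor$.

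Put $2p$ copies of the board from Lemma 5.4 in series, and then $q$ copies of the result in parallel. This realizes $f=\mathrm{AND}_q\circ\mathrm{EX}_p\circ g^{\circ r}$. The height is $b=2q\omega^r\le\beta$ and the length is $\ell=2p\Lambda^r+2b$. Hence $2\ell+b\le n/2+5\beta\le n$.

By Fact 3.2 and Corollary 5.2,
$$Q(f)=\Omega\bigl(\sqrt q\cdot p\cdot\Lambda^r\omega^{\gamma r}\bigr)=\Omega\bigl(n\sqrt\beta\cdot(\omega^r)^{\gamma-1/2}\bigr).$$
Finally, $\omega^r=\Omega(\min(\beta,n^c))$ because $\omega$ is a constant. ∎

## 6 Step 4: From the Grid to Strings

Fix a board from Lemma 5.5 and set $\Gamma=\ell\lfloor\sqrt n\rfloor+1$, which exceeds the cost of every route. The *gain* of an open cell is $\Gamma$ minus its cost. Blocked cells and positions outside the board have gain $0$.

A route has total gain greater than $(\ell-1)\Gamma$. It therefore beats every collection of fewer than $\ell$ open cells.

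### 6.1 Weighted Edit Distance and Dynamic Time Warping

*Proof of Main Theorems 1 and 2.* Let $X$ and $Y$ have length $n$ and consist of $2n$ distinct letters in total. Map each cell $(\tau,v)$ to the pair
$$(i,j)=(2\tau+v,\ 2\tau-v+b)\in[0..n)^2 .$$
This map is injective. Let $G(i,j)$ be the gain of the cell mapped to $(i,j)$, or $0$ if there is none. Set
$$w(X[i],Y[j])=w(Y[j],X[i])=2\Gamma-G(i,j).$$
Put every other pair of distinct symbols, including $\bot$, at distance $\Gamma$. All nonzero distances lie between $\Gamma$ and $2\Gamma\le n^2$, so $w$ is a metric.

An alignment is determined, up to its cost, by the pairs that it aligns. These form a *chain*, strictly increasing in both coordinates, and the alignment costs $2n\Gamma$ minus the total gain of the chain.

The image of $(\tau,v)$ precedes that of $(\tau',v')$ in both coordinates exactly when $|v'-v|<2(\tau'-\tau)$. Hence a chain contains at most one cell from each column. Moreover, $\ell$ open cells form a chain exactly when they form a route. By the choice of $\Gamma$,
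$$\mathrm{ed}^w(X,Y)=(2n-\ell)\Gamma+(\text{value of the board}).$$
Comparing this distance with a fixed threshold thus computes $f(y)$. Each value of $w$ depends on at most one variable $y_e$, so two queries to $y$ simulate one query to $w$. Every algorithm therefore needs at least $Q(f)/2$ queries.

For Main Theorem 1, take $\gamma=0.58$ and $\beta=n/10$. Lemma 5.5 gives $\Omega(n^{3/2+\varepsilon})$ with $\varepsilon=0.08c$. The bound for DTW follows from Fact 3.4.

For Main Theorem 2, we may assume $\gamma\ge1/2$. For $\beta\le n^c$, Lemma 5.5 gives $\Omega(n\beta^\gamma)$. All cells map to pairs with $|i-j|\le b\le\beta$. Before, between, and after the pairs of an optimal route, we can proceed by substitutions and by gaps of only one kind. A substitution costs no more than two gaps, so this yields an optimal alignment inside the band. ∎

### 6.2 Unit-Cost Edit Distance of Run-Length Encoded Strings

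Take the board used for Main Theorem 1, and index its variables by their cells. Let $\Psi_n$ be the property of the table $(y_{\tau,v})$ that the value of the board is at most the constant $o$ from Definition 5.3. Entries that correspond to no variable are ignored. Then $Q(\Psi_n)\ge Q(f)=\Omega(n^{3/2+\varepsilon})$.

Our reduction follows the gadget approach of [ABV15, AHVW16]. Large weights allow for a short self-contained version.

**Lemma 6.1.** *Suppose that $y_{\tau,v}=\phi(\tau,v)$ for a formula $\phi$ of size $s$. In $n(s\log n)^{O(1)}$ time, we can construct an integer $o'$ and strings $P_\tau$ for $\tau\in[0..\ell)$ and $Q_j$ for $j\in[0..2\ell-1)$, with letter weights $(ns)^{O(1)}$, such that*
$$\mathrm{WLCS}(P_\tau,Q_j)=o'+\mathrm{gain}(\tau,j-2\tau).$$

*Proof.* All heights in our construction are powers of two, and parallel composition stacks identical layouts. By induction, each column therefore has one of two forms, for some exponent $a$:

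- it is open exactly at the rows $v\equiv0\pmod{2^a}$; or
- it is blocked exactly at the rows $v\equiv-1\pmod{2^a}$.

Its open cells are either all cost-free or all carry variables with the same coefficient. We can list these descriptions in $\tilde O(n)$ time by following the construction.

Subtraction and comparison of $O(\log n)$-bit integers have formulas of size $(\log n)^{O(1)}$. Hence each bit of $\mathrm{gain}(\tau,j-2\tau)$ has an AND/OR formula of size $(s\log n)^{O(1)}$ in which every leaf depends only on $\tau$ or only on $j$.

We convert each formula into a $(\max,+)$-expression whose value is a known offset plus the truth value. Suppose that $E_1,E_2$ are such expressions, with offsets $o_1,o_2\ge0$.

- For OR, use $\max(E_1+o_2,\,E_2+o_1)$, with offset $o_1+o_2$.
- For AND, use $\max(E_1+E_2,\,o_1+o_2+1)$, with offset $o_1+o_2+1$.

Scale the leaves for bit $e$ by $2^e$, and add up the expressions for all bits. The result has value $o'+\mathrm{gain}(\tau,j-2\tau)$ for a known $o'$.

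Finally, we turn this expression into a pair of strings. A leaf that is always zero becomes a pair of empty strings. Every other leaf gets a private letter whose weight is its nonzero value. We omit this letter from the $P$-string if the leaf depends on $\tau$ and is zero. We omit it from the $Q$-string if the leaf depends on $j$ and is zero.

Given pairs $(P,Q)$ and $(P',Q')$ over disjoint alphabets, the pair $(PP',QQ')$ realizes the sum of their WLCS values. The pair $(PP',Q'Q)$ realizes the maximum, because no common subsequence can use both alphabets. ∎

*Proof of Main Theorem 3.* Introduce four new letters `(`, `)`, `<`, `>`. Give them a common weight larger than the total weight of all strings $P_\tau$. Set
$$U_\tau=\texttt{(<}\,P_\tau\,\texttt{>)},\qquad V_j=\texttt{(<}\,Q_j\,\texttt{>)},$$
$$U=U_0\ \texttt{()()}\ U_1\ \texttt{()()}\cdots\texttt{()()}\ U_{\ell-1},\qquad V=V_0V_1\cdots V_{2\ell-2}.$$

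Call a common subsequence *full* if it uses all round brackets of $V$ and all angle brackets of $U$. Matching $U_\tau$ with $V_{2\tau}$ gives a full one. Every other common subsequence has fewer brackets, so every optimal one is full.

In a full common subsequence, both angle brackets of $U_\tau$ are matched inside a single block $V_{j(\tau)}$. Otherwise, the round brackets of $V$ between them would remain unmatched. Between the angle brackets of $U_\tau$ and those of $U_{\tau+1}$, the string $U$ contains exactly three copies of `)(`. Hence $1\le j(\tau+1)-j(\tau)\le3$. Similarly, $j(0)=0$ and $j(\ell-1)=2\ell-2$.

Conversely, each sequence $j(\cdot)$ with these properties yields full common subsequences. In them, $P_\tau$ can be matched optimally against $Q_{j(\tau)}$ and against nothing else.

Substitute $v_\tau=j(\tau)-2\tau$. The admissible sequences are exactly those with $v_0=v_{\ell-1}=0$ and $|v_{\tau+1}-v_\tau|\le1$. By Lemma 6.1 and the choice of $\Gamma$, the quantity $\mathrm{WLCS}(U,V)$ equals a known constant minus the value of the board.

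Let $\hat U,\hat V$ be as in Fact 3.5. Obtain $V^\#$ from $\hat V$ by inserting $|\hat U|$ copies of a fresh letter $\#$ at both ends and between the expansions of consecutive letters of $V$. We claim that
$$\mathrm{ed}(\hat U,V^\#)=|V^\#|-\mathrm{WLCS}(U,V).$$
For the lower bound, every unmatched letter of $V^\#$ costs one edit, and Fact 3.5 bounds the number of matched letters. For the upper bound, match the expansions of the letters in an optimal weighted common subsequence. Substitute the remaining letters of $\hat U$ with copies of $\#$, and insert the rest of $V^\#$.

The run-length encodings of $\hat U$ and $V^\#$ can be built in $n(s\log n)^{O(1)}$ time. This proves the first part of the theorem.

For the second part, NC-QSETH [BPS21] asserts that evaluating a compression-oblivious property $\Psi$ on the truth table of a given NC circuit takes $\Omega(Q(\Psi))$ quantum time. An NC circuit on $O(\log n)$ inputs unfolds into a formula of size $2^{(\log\log n)^{O(1)}}=n^{o(1)}$. An $O(r^{3/2+\varepsilon'})$-time algorithm would therefore evaluate $\Psi_n$ in $n^{3/2+\varepsilon'+o(1)}+n^{1+o(1)}$ time, contradicting the hypothesis. ∎
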